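\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\gbar}{\overline{g}}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\nb}{\underline{n}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[AdS black holes with dissipative boundary conditions]
{On the instability of large anti-de Sitter black holes with dissipative boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linearized Einstein equations around four dimensional anti-de Sitter black holes when the
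Weyl curvature obeys a dissipative condition at conformal infinity. Such conditions were expected to make
the black holes stable. We show that this is false: for each real reflection coefficient $c\in[-1,1)$, all
sufficiently large Schwarzschild--AdS black holes have exponentially growing perturbations. For the
optimally dissipative condition $c=0$ this happens whenever the horizon radius is at least $12$ times the
AdS radius, whereas solutions of the Teukolsky equation decay faster than any power of time if the horizon
radius is at most the AdS radius. We also find growing Teukolsky modes on large Kerr--AdS black holes, for
every value of the rotation parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{secIntro}

Thirty years ago Friedrich \cite{Fr} solved the four dimensional Einstein equations $\mathrm{Ric}=-3g$,
locally in time, for a whole family of boundary conditions at conformal infinity. Much work has since been
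devoted to the effect of this choice on the long time behavior. With reflecting conditions, waves outside an
anti-de Sitter (AdS) black hole decay in general no faster than logarithmically. See \cite{HS} for scalar
fields and \cite{GH2} for gravitational perturbations. For optimally dissipative conditions, Holzegel, Luk,
Smulevici and Warnick \cite{HLSW} conjectured that AdS space is asymptotically stable, and proved that its
linearized Weyl tensor decays faster than any power of time. N\"utzi \cite{Nu} recently extended this decay
to the full linearized equations.

The corresponding question for black holes has remained open. For the scalar model, Graf and Holzegel
\cite[\S1]{GH1} record the expectation of fast polynomial decay on Kerr--AdS below the Hawking--Reall bound.
Tullini \cite{Tu} proved polynomial decay for the conformal wave equation on Schwarzschild--AdS. The
Regge--Wheeler equation is proposed there as the next step, with the expectation of decay rates that could
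lead to the nonlinear stability of Schwarzschild--AdS. We show that the answer for gravity depends on the
size of the black hole.

Let $M>0$, and let the horizon radius $r_+$ be given by $2M=r_+^3+r_+$. In terms of the advanced time $v$ and
of $z=1/r$, the Schwarzschild--AdS metric is $g=z^{-2}\gbar$, where
\begin{equation}\label{eqMetric}
\gbar=-h\,dv^2-2\,dv\,dz+g_{\bS^2},\qquad h(z)=1+z^2-2Mz^3 .
\end{equation}
We work on $\bR\times[0,z_+]\times\bS^2$, with $z_+=1/r_+$. Conformal infinity is $\{z=0\}$ and the future
event horizon is $\{z=z_+\}$. A prime stands for $\partial_z$. The outgoing and ingoing null vectors
\[
n=2\partial_v-h\partial_z,\qquad \nb=\partial_z
\]
are, at infinity, the sum and the difference of $\partial_v$ and the outward unit normal.

Let $\mathcal W=z^{-1}W(\gbar)$ be the rescaled Weyl tensor. Given a variation of $g$, we denote by $\alpha$
and $\ab$ the variations of the trace-free parts of $\mathcal W(n,\cdot,n,\cdot)$ and
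$\mathcal W(\nb,\cdot,\nb,\cdot)$ on the spheres. These are the Teukolsky quantities. They do not depend on the
gauge or on the way the null frame is perturbed. At infinity $\alpha$ carries the incoming radiation and $\ab$
the outgoing radiation.

\begin{defn}\label{defBC}
A \emph{regular perturbation} is a solution $k$ of the linearization of $\mathrm{Ric}=-3g$ at $g$ such that
$z^2k$, $\alpha$ and $\ab$ are smooth up to the horizon and up to infinity. It has \emph{reflection
coefficient} $c\in[-1,1]$ if
\begin{equation}\label{eqBC}
\alpha=c\,\ab\qquad\text{on }\{z=0\}.
\end{equation}
\end{defn}

The conditions \eqref{eqBC} belong to Friedrich's family. The outward energy flux of his symmetric hyperbolic
form of the Bianchi equations is a positive multiple of $|\ab|^2-|\alpha|^2$, so \eqref{eqBC} is
\emph{dissipative} when $|c|<1$. The case $c=0$ is the \emph{optimally dissipative} condition of
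\cite{HLSW,Nu}. The case $c=1$ holds when the conformal class at infinity is kept fixed. Our main result is
the following (see Theorem \ref{thmGrowth} for a more precise statement):

\begin{thm}\label{main1}
Let $c\in[-1,1)$ and set
\begin{equation}\label{eqK}
\eta=\frac{1+c}{1-c},\qquad K=\max\{16,24\eta\}.
\end{equation}
If $r_+^2\geq 6K$, there is a regular perturbation $k=e^{sv}k_0$ with reflection coefficient $c$, where $k_0$
does not depend on $v$, such that $\ab\not\equiv0$ and
\[
s>r_+/\sqrt K .
\]
In particular, every Schwarzschild--AdS black hole with $r_+\geq12$ is linearly unstable for the optimally
dissipative boundary condition.
\end{thm}

For the reflecting condition which fixes the conformal class there are no growing modes, whatever the mass
\cite{GH1,GH2}. Thus any amount of dissipation, however small, destabilizes the sufficiently large black holes.

Small black holes behave as expected. Recall that $\alpha$ solves the Teukolsky equation (see \cite{Kh,GH1}),
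which in our normalization reads
\begin{equation}\label{eqTeuk}
2\partial_v\alpha'=h\alpha''-h'\alpha'-(6Mz+\mathcal L-2)\alpha .
\end{equation}
Here $\mathcal L$ acts on the tensor harmonics of order $\ell\geq2$ as multiplication by $L=\ell(\ell+1)$. For
$c=0$ the boundary condition involves $\alpha$ alone, and we have (see also Theorem \ref{thmDecay}):

\begin{thm}\label{main2}
Let $r_+\leq1$. For every $j\geq0$ there are constants $C$ and $d$ such that each smooth solution of
\eqref{eqTeuk} on $\{v\geq0\}$ which vanishes on $\{z=0\}$ satisfies
\begin{equation}\label{eqDecay}
|\alpha|+|\alpha'|+|\alpha''|\leq C(1+v)^{-j}\,\big\|\alpha|_{v=0}\big\|_{C^d}.
\end{equation}
\end{thm}

All our results concern the linearized problem. We do not decide what happens for $c=0$ and $1<r_+<12$, and
we do not reconstruct the even parity part of the metric from Theorem \ref{main2}.

The closest earlier instability results that we know are those of Holzegel and Warnick \cite{HW} for scalar
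fields, and of Araneda and Dotti \cite{AD}, which include the gravitational master equations. They concern
Robin conditions, which conserve an energy. The endpoint $c=-1$ of Theorem \ref{main1} is of this type, but the
dissipative conditions are not. Bakas \cite{Ba} expressed the boundary curvature through the master fields.
He noted that the usual proof of mode stability is inconclusive for general boundary conditions, and that the
Regge--Wheeler potential of a large black hole takes negative values.

The mechanism behind Theorems \ref{main1} and \ref{main2} is as follows. Perturbations of odd parity are
generated by solutions of the Regge--Wheeler equation
\begin{equation}\label{eqRW}
2\partial_v\psi'=(h\psi')'-P\psi,\qquad P=L-6Mz .
\end{equation}
The condition $\alpha=0$ does not translate into the absorbing condition for $\psi$ used in the scalar model.
It contains one more term, and because of this term a wave of real frequency $\omega$ sends out a flux of
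Regge--Wheeler energy equal to $(\omega^2-L/2)|\psi|^2$. So the boundary supplies energy to slow waves.
Whether this matters is decided by an $L^2$ estimate. When $P\geq0$ we obtain a quadratic form which is
coercive for $\omega^2<3L/4$, and this covers all the slow waves. When $r_+$ is large the function $z$ is
almost a stationary solution of \eqref{eqRW}. Using a translate of it as a test function in an exponentially
weighted quadratic form, we find growing modes.

We give two applications of this analysis: the decay of solutions of the Regge--Wheeler equation on small
black holes, and the existence of growing Teukolsky modes on large Kerr--AdS black holes. The latter satisfy
the Hawking--Reall bound, so superradiance plays no role. See Theorems \ref{thmRW} and \ref{thmKerr}.

In \S\ref{secBasic} we compute the boundary condition and prove the $L^2$ estimates. In \S\ref{secWeyl} we
deduce Theorems \ref{main1} and \ref{main2} from them. The applications are in \S\ref{secAppl}.

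\section{Basic Estimates}\label{secBasic}

This section leads to Proposition \ref{propUpper}, on which the instability rests, and to the resolvent
estimate of Proposition \ref{propRes}, on which the decay rests. We fix $\ell\geq2$, so that $L\geq6$. Unless
otherwise stated, integrals and norms are taken on $(0,z_+)$ with respect to $dz$, and $\|\cdot\|$ is the $L^2$
norm. We will use the tortoise coordinate and the surface gravity
\[
x=-\int_0^z\frac{dz}{h},\qquad \kappa=-\tfrac12h'(z_+)>0,
\]
as well as the identities
\begin{equation}\label{eqh}
h'=(2-6Mz)z,\qquad 3h-zh'=3+z^2,\qquad 6Mz_+=3(1+r_+^2).
\end{equation}

We start with the boundary condition. The metric $\gbar$ is the product of $\gamma=-h\,dv^2-2\,dv\,dz$ and the
unit sphere. We use indices $a,b$ on the first factor and $A,B$ on the second. Let $*$ be the Hodge star of
$\gamma$, with the orientation for which $(*\vartheta)(n)=\vartheta(n)$ and
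$(*\vartheta)(\nb)=-\vartheta(\nb)$ for all $1$-forms $\vartheta$. Let $Y_A\not\equiv0$ be a divergence free
vector harmonic of order $\ell$. Then $Y_{AB}=\nabla_{(A}Y_{B)}$ is trace-free and not identically zero.

\begin{lem}\label{lmOdd}
Let $\psi(v,z)$ be a smooth solution of \eqref{eqRW} and set $\vartheta=*(z\,d\psi-\psi\,dz)$. Then
\[
k=z^{-2}(\vartheta\otimes Y+Y\otimes\vartheta)
\]
is a regular perturbation. On $\{z=0\}$ we have, up to a common sign,
\begin{equation}\label{eqBdry}
\alpha=(4\partial_v^2\psi-2\partial_v\psi'+L\psi)\,Y_{AB},\qquad
\ab=-(2\partial_v\psi'+L\psi)\,Y_{AB}.
\end{equation}
\end{lem}

\begin{proof}
We use the Regge--Wheeler reduction with a cosmological constant \cite{CL,KI}: the symmetric tensor whose only
nonzero components are $k_{aB}=k_{Ba}=(*d(r\psi))_aY_B$ solves the linearized equations whenever
$\Box_\gamma\psi=(L-6M/r)\psi$. This equation is \eqref{eqRW}, and $*d(r\psi)=z^{-2}\vartheta$.

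We compute the curvature in the metric $\gbar$, whose variation $z^2k$ is smooth. The curvature of a product
has no mixed components. Hence the zeroth order terms in the formula for the linearized Riemann tensor do not
contribute to the component $aAbB$, and
\[
\delta\overline R_{aAbB}=\tfrac12\left(\nabla_b\vartheta_a\,\nabla_AY_B+\nabla_a\vartheta_b\,\nabla_BY_A\right).
\]
For the same reason, the variation of the null frame does not contribute. After we contract $a$ and $b$ with
the same null vector, the Ricci part of the curvature is a multiple of the metric of the sphere. Therefore
\[
z\alpha=(\nabla\vartheta)(n,n)\,Y_{AB},\qquad z\ab=(\nabla\vartheta)(\nb,\nb)\,Y_{AB}.
\]
Since $*$ is parallel and $\nabla^2z=\frac12h'\gamma$, this gives
\[
\alpha=\nabla^2\psi(n,n)\,Y_{AB},\qquad \ab=-\nabla^2\psi(\nb,\nb)\,Y_{AB},
\]
and both are smooth. Finally $\nabla_{\nb}\nb=0$ and $\nabla_nn=-h'n$. At $z=0$, where $h=1$ and $h'=0$, the
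two Hessians are thus $(2\partial_v-\partial_z)^2\psi$ and $\psi''$. There \eqref{eqRW} reads
$\psi''=2\partial_v\psi'+L\psi$, and \eqref{eqBdry} follows.
\end{proof}

Inserting $\psi=e^{sv}\phi(z)$ in \eqref{eqRW} and allowing a source, we are led to
\begin{equation}\label{eqODE}
(h\phi')'-2s\phi'-P\phi=F,\qquad \re s\geq0 .
\end{equation}
As in \cite{Wa}, the only condition at the horizon is smoothness. Set $E=e^{2sx}$, so that $E'=-2sE/h$. The
smooth solutions of \eqref{eqODE} are those of the Volterra equation
\[
\phi'(z)=-\frac1{Eh}\int_z^{z_+}E\,(P\phi+F).
\]
The function $E$ is $(z_+-z)^{s/\kappa}$ times a smooth function without zeros. So the right-hand side is bounded
by a constant times $\sup_{[z,z_+]}|P\phi+F|$, and it has as many continuous derivatives as $P\phi+F$. It follows
that, for smooth $F$, there is exactly one smooth solution with a given value $\phi(z_+)$, and that it depends
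continuously on $s$ in $C^1$. We write $\phi_s$ for the solution with $F=0$ and $\phi_s(z_+)=1$.

\begin{lem}\label{lmPos}
Let $s\geq0$ be real. Then $\phi_s>0$ on $[0,z_+]$, so that $m(s)=-\phi_s'(0)/\phi_s(0)$ is continuous on
$[0,\infty)$. For every smooth real function $\chi$,
\begin{equation}\label{eqVar}
m(s)\,\chi(0)^2\leq\int E\left(h\chi'^2+P\chi^2\right).
\end{equation}
Moreover $m(s)>-s$ when $s$ is large.
\end{lem}

\begin{proof}
Write $\phi=\phi_s$ and $V=Eh(z\phi'-\phi)$. From $(Eh\phi')'=EP\phi$ and \eqref{eqh} we get
\[
V'=E\,(zP-h'+2s)\,\phi=E\left((L-2)z+2s\right)\phi .
\]
Suppose that $\phi$ vanishes somewhere, and let $z_0<z_+$ be its largest zero. Then $V(z_0)\geq0$ and $V'>0$ on
$(z_0,z_+)$. This contradicts $V(z_+)=0$. Hence $\phi>0$, and \eqref{eqVar} follows from the classical ground
state identity
\[
\int E\left(h\chi'^2+P\chi^2\right)=\int Eh\phi^2\left((\chi/\phi)'\right)^2+m(s)\chi(0)^2 .
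\]
The function $\mu=-h\phi'/\phi$ vanishes at $z_+$ and solves the Riccati equation
$\mu'=-P+(\mu^2+2s\mu)/h$. If $s>0$ and $s^2>\max(-hP)$, then $\mu'<0$ wherever $\mu=-s$. At the largest such
point we would have $\mu'\geq0$, so there is none. Thus $m(s)=\mu(0)>-s$.
\end{proof}

\begin{prop}\label{propUpper}
If $\sqrt L\leq s\leq r_+/4$, then
\[
s+m(s)<-\frac{r_+^2}{16\,s}.
\]
\end{prop}

\begin{proof}
Set $\nu=sz_+\leq\frac14$ and $\delta=4\nu z_+$, and take $\chi=z+\delta$ in \eqref{eqVar}. We have
$-6Mz^3=zh'-2z^2$, and an integration by parts gives $\int E\,(h+zh')=2s\int Ez$. Hence
\[
m(s)\delta^2\leq\int E\left[2sz-2z^2+L(z+\delta)^2-6M(2\delta z^2+\delta^2z)\right].
\]
Let $\zeta=z/z_+$. Then $h=1-\zeta^3+z_+^2\zeta^2(1-\zeta)\geq1-\zeta$, and so
\[
1\geq E\geq(1-\zeta)^{2\nu}\geq1-\zeta .
\]
In particular $\int Ez^2\geq z_+^3/12$ and $\int Ez\geq z_+^2/6$. We also have $6M\geq3z_+^{-3}$ and
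$L(z+\delta)^2\leq s^2(2z_+)^2=4\nu^2$. Dropping the negative term $-2z^2$, we obtain
\[
m(s)\delta^2<z_+\left(\nu+4\nu^2-2\nu-8\nu^2\right)=-z_+(\nu+4\nu^2).
\]
Since $s\delta^2=16\nu^3z_+\leq4\nu^2z_+$, we conclude that
$s+m(s)<-\nu z_+/\delta^2=-r_+^2/(16s)$.
\end{proof}

In the rest of this section we assume that
\begin{equation}\label{eqSmall}
L\geq3(1+r_+^2).
\end{equation}
By \eqref{eqh}, this means that $P\geq0$ on $[0,z_+]$. We write $I_1\lesssim I_2$ if
$I_1\leq C(|s|+L)^NI_2$, with $C$ and $N$ depending only on $r_+$. The symbol $O(\cdot)$ is used in the same
sense. The next lemma bounds a solution of real frequency by its values at the two ends. Its proof uses a
standard current from the study of waves on black holes, see e.g.\ \cite{DRS}.

\begin{lem}\label{lmProp}
Let $\phi\in C^2[0,z_+]$ solve \eqref{eqODE} with $s=i\omega$, where $\omega\in\bR$ and $|\omega|\geq1$. Then
\[
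\|\phi\|^2\lesssim B:=|\phi(0)|^2+|\phi'(0)|^2+|\phi(z_+)|^2+\|F\|\,\|\phi\|_{H^1}+\|F\|^2 .
\]
\end{lem}

\begin{proof}
Let $u=e^{i\omega x}\phi$. Since $\partial_x=-h\partial_z$, we have
\[
u_x=e^{i\omega x}(i\omega\phi-h\phi'),\qquad u_{xx}=(hP-\omega^2)u+e^{i\omega x}hF .
\]
The function $Q=|u_x|^2+(\omega^2-(L-4)h)|u|^2$ therefore satisfies
\[
Q'=-(L-4)h'|u|^2-2\re\left(\overline{u_x}\left[(4-6Mz)u+e^{i\omega x}F\right]\right).
\]
On the set $I=\{(L-3)h\leq\omega^2\}$ we have $Q\geq|u_x|^2+h|u|^2$, hence
\[
\left|Q'+(L-4)h'|u|^2\right|\leq Ch^{-1/2}Q+2|F|\,|u_x|,
\]
where $C$ depends only on $r_+$. Now $h$ increases on $[0,\frac1{3M}]$ and decreases on $[\frac1{3M},z_+]$. So
each point of $I$ is reached from $0$ or from $z_+$ along a segment of $I$ on which $h$ increases in the
direction of travel. On this segment the term containing $h'$ has the favorable sign. As $h^{-1/2}$ is
integrable, Gronwall's lemma gives $Q\lesssim B$ on $I$. Since $Q\geq\omega^2|u|^2/(L-3)$ on $I$, we get
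$|u|^2\lesssim B$ there.

The complement $J$ of $I$ is empty, or is an interval whose closure does not contain $z_+$. At its endpoints
$|u|^2\lesssim B$. Let $\chi$ be the affine function of $x$ which agrees with $u$ at these endpoints, and set
$\xi=u-\chi$. Then $|\chi|^2\lesssim B$ on $J$ and
\[
-(h\xi')'+(P-\omega^2/h)\,\xi=-e^{i\omega x}F-(P-\omega^2/h)\,\chi .
\]
On $J$ we have $3-6Mz\leq P-\omega^2/h\leq L$. By the first identity in \eqref{eqh},
\[
\int_J\left(h|\xi'|^2+(2-6Mz)|\xi|^2\right)=\int_Jhz^2\left|(\xi/z)'\right|^2\geq0 .
\]
Multiplying the equation for $\xi$ by $\overline\xi$ and integrating, we find
$\|\xi\|^2_{L^2(J)}\lesssim B$. The lemma follows.
\end{proof}

Let $U(v,z)$ be a coefficient of order $\ell$ in the harmonic expansion of a solution of \eqref{eqTeuk} which
vanishes at $z=0$. Then $w=U'$ solves $\partial_vw=\mathcal Aw$, where
\[
2\mathcal Aw=hw'-h'w-(6Mz+L-2)\int_0^zw .
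\]
Since $h''=2-12Mz$, differentiating twice and setting $\phi=w'$ gives
\begin{equation}\label{eqChandra}
2(\mathcal Aw)'=h\phi'-Pw-6M\int_0^zw,\qquad 2(\mathcal Aw)''=(h\phi')'-P\phi .
\end{equation}
This is Chandrasekhar's transformation, in the form used in \cite{DHR,GH1}.

\begin{prop}\label{propRes}
Assume \eqref{eqSmall} and let $\re s\geq0$. Then every $w\in C^3[0,z_+]$ satisfies
\[
\|w\|_{H^2}\lesssim\|(s-\mathcal A)w\|_{H^2},
\]
and $s-\mathcal A$ is a bijection of $C^\infty[0,z_+]$.
\end{prop}

\begin{proof}
Let $f=(s-\mathcal A)w$, $\phi=w'$, $w_0=w(0)$ and $\sigma=\re s$. By \eqref{eqChandra}, the relation between
$f$ and $w$ is equivalent to \eqref{eqODE} with $F=-2f''$, together with
\begin{equation}\label{eqInit}
\phi(0)=2sw_0-2f(0),\qquad \phi'(0)=2s\phi(0)+Lw_0-2f'(0).
\end{equation}
Set $G=\|f\|_{H^2}$ and $X=\|\phi\|_{H^1}+G$. Integrating \eqref{eqODE} we see that $|\phi'(0)|\lesssim X$.
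Hence $|w_0|\lesssim X$ by \eqref{eqInit}, and $\|w\|_{H^2}\lesssim X$. So it is enough to show that
\begin{equation}\label{eqGoal}
X^2\lesssim GX .
\end{equation}
From \eqref{eqInit} we also get
\begin{equation}\label{eqInit2}
\begin{aligned}
|\phi(0)|^2&=4|s|^2|w_0|^2+O(GX),\\
\phi'(0)\overline{\phi(0)}&=2\overline s\,(4s^2+L)|w_0|^2+O(GX).
\end{aligned}
\end{equation}

We first multiply \eqref{eqODE} by $\overline\phi+z\overline\phi{}'$, whose second term is a red-shift multiplier
in the sense of \cite{DR}. We take the real part and integrate by parts. Using $3h-zh'=3+z^2$ and
$P-\frac12(zP)'=\frac L2$, we see that the mass disappears from the integral:
\begin{multline*}
\int\left[\left(\frac{3+z^2}2+2\sigma z\right)|\phi'|^2+2\re(s\phi'\overline\phi)+\frac L2|\phi|^2\right]\\
+\frac{z_+P(z_+)}2|\phi(z_+)|^2+\re\big(\phi'(0)\overline{\phi(0)}\big)
=-\re\int F(\overline\phi+z\overline\phi{}').
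\end{multline*}
Here $P(z_+)\geq0$ and $\re(\overline s(4s^2+L))=\sigma(4|s|^2+L)\geq0$. Thus
\begin{equation}\label{eqCoer}
\frac32\|\phi'\|^2-2|s|\,\|\phi'\|\,\|\phi\|+\frac L2\|\phi\|^2\lesssim GX .
\end{equation}
If $|s|^2\leq\frac58L$, the left-hand side is at least
$(1-\sqrt{5/6})(\frac32\|\phi'\|^2+\frac L2\|\phi\|^2)$, and \eqref{eqGoal} follows.

Assume now that $|s|^2\geq\frac58L$. From \eqref{eqCoer} we still have
\begin{equation}\label{eqRed}
X^2\lesssim\|\phi\|^2+GX .
\end{equation}
Multiplying \eqref{eqODE} by $\overline{s\phi}$, integrating the real part and using \eqref{eqInit2}, we obtain
\[
\sigma\int\left(h|\phi'|^2+P|\phi|^2\right)+|s|^2|\phi(z_+)|^2+\left(4|s|^4+2L\re s^2\right)|w_0|^2=O(GX).
\]
The coefficient of $|w_0|^2$ is at least $2|s|^2(2|s|^2-L)\geq1$. In view of \eqref{eqInit},
\begin{equation}\label{eqEn}
\sigma\int h|\phi'|^2+|\phi(z_+)|^2+|\phi(0)|^2+|\phi'(0)|^2\lesssim GX .
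\end{equation}
If $\sigma\leq1$, then $|\mathrm{Im}\,s|\geq1$, and we can apply Lemma \ref{lmProp} with the source
$F+2\sigma\phi'$. Together with \eqref{eqRed} and \eqref{eqEn} it gives
\[
X^2\leq\Lambda\,(GX+\sigma X^2),\qquad \Lambda=C(|s|+L)^N\geq1 .
\]
This proves \eqref{eqGoal} when $\sigma\leq1/(2\Lambda)$. When $\sigma\geq1/(2\Lambda)$, Estimate \eqref{eqEn}
gives $\int h|\phi'|^2\lesssim GX$. We have $|\phi(z)-\phi(0)|^2\leq|x(z)|\int h|\phi'|^2$, and $x$ is an
integrable function of $z$. Hence $\|\phi\|^2\lesssim GX$, and \eqref{eqGoal} follows from \eqref{eqRed}.

Finally, let $f$ be smooth. A smooth solution of \eqref{eqODE} with $F=-2f''$ exists for each value of
$\phi(z_+)$. So \eqref{eqInit} is a linear system of two equations for the two unknowns $\phi(z_+)$ and $w_0$.
By the estimate just proved, the homogeneous system has only the zero solution. Hence the system is uniquely
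solvable.
\end{proof}

\section{Growth and decay of the Weyl tensor}\label{secWeyl}

We now prove the two theorems of the introduction. We treat first the multipoles which are low compared to
$r_+$, and then those which are high. Theorem \ref{main1} is contained in the case $\ell=2$ of the following
result.

\begin{thm}\label{thmGrowth}
Let $c\in[-1,1)$, let $K$ be as in \eqref{eqK}, and let $\ell\geq2$ satisfy $L\leq r_+^2/K$. Then there is a
regular perturbation $e^{sv}k_0$ of odd parity and order $\ell$, with reflection coefficient $c$ and with
$s>r_+/\sqrt K$. If $|c|<1$, there is a second one with $0<s<\sqrt L$. For both of them $\ab$ does not vanish
identically at infinity.
\end{thm}

\begin{proof}
We apply Lemma \ref{lmOdd} to $\psi=e^{sv}\phi_s$, with $s>0$. By \eqref{eqBdry}, Condition \eqref{eqBC} becomes
\[
\left(4s^2+(1+c)L\right)\phi_s(0)=2(1-c)\,s\,\phi_s'(0),
\]
that is to say
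\[
Z(s):=s+m(s)+\eta\left(s+\frac L{2s}\right)=0 .
\]
By Lemma \ref{lmPos}, $Z$ is continuous on $(0,\infty)$ and positive for large $s$. If $\eta>0$, it is also
positive for small $s$. On the other hand, the interval $[\sqrt L,r_+/\sqrt K]$ is not empty, and on it
Proposition \ref{propUpper} yields
\[
Z(s)<-\frac{r_+^2}{16s}+\frac32\eta s=\frac{24\eta s^2-r_+^2}{16s}\leq0 .
\]
So $Z$ has a zero to the right of this interval and, if $\eta>0$, another one to its left. At a zero of $Z$ we
have $\phi_s(0)>0$ and $\phi_s'(0)>0$. By \eqref{eqBdry}, $\ab$ is then a nonzero multiple of $e^{sv}Y_{AB}$ at
infinity. In particular the perturbation is not pure gauge.
\end{proof}

Since $Y$ ranges over a space of dimension $2\ell+1$, the number of independent growing modes is at least of
order $r_+^2$ as $r_+\to\infty$.

If $r_+\leq1$, then \eqref{eqSmall} holds for all $\ell\geq2$. Hence Theorem \ref{main2} is a special case of
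the next statement.

\begin{thm}\label{thmDecay}
Let $r_+>0$. Estimate \eqref{eqDecay} holds, with $C$ and $d$ depending only on $j$ and $r_+$, for all smooth
solutions of \eqref{eqTeuk} on $\{v\geq0\}$ which vanish on $\{z=0\}$ and contain only harmonics with
$L\geq3(1+r_+^2)$.
\end{thm}

\begin{proof}
Let $R(s)$ be the inverse of $s-\mathcal A$ on $C^\infty[0,z_+]$. By Proposition \ref{propRes} it extends to an
operator on $H^2$, of norm at most $C(|s|+L)^N$ for $\re s\geq0$. We may take $N$ to be an integer. By the
resolvent identity, $R$ is holomorphic for $\re s>0$ and smooth up to the imaginary axis, with $dR/ds=-R^2$.

Let $w$ be a smooth solution of $\partial_vw=\mathcal Aw$ for $v\geq0$. For any smooth $u$ we have
$2\re\int hu'\overline u=-|u(0)|^2-\int h'|u|^2$. Applying this to the derivatives of $w$, we see that
$\|w(v)\|_{H^4}$ grows at most exponentially. So for large $\re s$ the Laplace transform of $w$ belongs to
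$C^3$, and by Proposition \ref{propRes} it is equal to
\[
R(s)w(0)=\sum_{q=0}^{p-1}\frac{(\mathcal A+1)^qw(0)}{(s+1)^{q+1}}+\frac{R(s)(\mathcal A+1)^pw(0)}{(s+1)^p}.
\]
Here $w(0)$ denotes the function $w|_{v=0}$, and we choose $p=N(j+1)+2$. We invert the Laplace transform and
move the contour to the imaginary axis:
\[
w(v)=e^{-v}\sum_{q=0}^{p-1}\frac{v^q}{q!}(\mathcal A+1)^qw(0)
+\frac1{2\pi}\int_\bR\frac{e^{i\omega v}R(i\omega)(\mathcal A+1)^pw(0)}{(1+i\omega)^p}\,d\omega .
\]
Our choice of $p$ allows $j$ integrations by parts in $\omega$. Since
$\|(\mathcal A+1)^pw(0)\|_{H^2}\leq CL^p\|w(0)\|_{H^{p+2}}$, we get
\begin{equation}\label{eqModeDecay}
\|w(v)\|_{H^2}\leq C(1+v)^{-j}L^{2p}\,\|w(0)\|_{H^{p+2}},
\end{equation}
with $C$ independent of $\ell$.

We apply \eqref{eqModeDecay} to the coefficients of $\alpha'$ in an orthonormal basis of tensor harmonics. The
factor $L^{2p}$ costs finitely many angular derivatives of the data. Summing over the basis, and using the
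Sobolev embeddings on $\bS^2$ and on $[0,z_+]$ together with $\alpha|_{z=0}=0$, we obtain \eqref{eqDecay}.
\end{proof}

\section{Applications}\label{secAppl}

By Lemma \ref{lmOdd}, the optimally dissipative condition for the Regge--Wheeler equation is
\begin{equation}\label{eqRWBC}
4\partial_v^2\psi-2\partial_v\psi'+L\psi=0\qquad\text{on }\{z=0\}.
\end{equation}
For this condition we can answer the question raised in \cite{Tu} for both small and large black holes.

\begin{thm}\label{thmRW}
If $r_+\geq12$, the problem \eqref{eqRW}, \eqref{eqRWBC} has exponentially growing smooth solutions. If
$r_+\leq1$, then for every $j$ there are $C$ and $d$, independent of $\ell\geq2$, such that all its smooth
solutions on $\{v\geq0\}$ satisfy
\[
\|\psi(v,\cdot)\|_{H^1}\leq C(1+v)^{-j}L^d\left(\|\psi(0,\cdot)\|_{H^d}+|\partial_v\psi(0,0)|\right).
\]
\end{thm}

\begin{proof}
The growing solutions were constructed in the proof of Theorem \ref{thmGrowth}. Given any solution $\psi$, set
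\[
w(v,z)=\frac{(\psi'-2\partial_v\psi)(v,0)}L+\int_0^z\psi .
\]
The function $\partial_vw-\mathcal Aw$ vanishes at $z=0$ by \eqref{eqRWBC}. By \eqref{eqChandra}, its first
derivative in $z$ vanishes at $z=0$ and its second derivative vanishes everywhere. Hence
$\partial_vw=\mathcal Aw$, and the estimate follows from \eqref{eqModeDecay}.
\end{proof}

Applied to a growing solution $\psi$, the same construction shows that the conclusion of Theorem \ref{main2}
fails for $r_+\geq12$.

We now turn to rotating black holes. Fix a rotation parameter $a$ with $|a|<1$. We set $b=1+a^2$, $\Xi=1-a^2$,
$y=\cos\theta$ and
\[
\Delta(r)=(r^2+a^2)(r^2+1)-2Mr,\qquad D(y)=(1-y^2)(1-a^2y^2).
\]
The horizon radius $r_+$ of the Kerr--AdS metric is the largest root of $\Delta$. We use the Teukolsky equation
for the curvature component $\Psi_0$ as it is stated in \cite[\S1.1]{GH1}, following \cite{Kh}. The time
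coordinate of \cite{GH1} is our $\Xi t$. An axisymmetric function $\Psi_0=e^{st}R(r)S(y)$ solves this equation
provided that, for some constant $\lambda$,
\begin{multline}\label{eqRad}
\Delta R_{rr}+3\Delta_rR_r+\frac{2s(r^2+a^2)\Delta_r-s^2(r^2+a^2)^2}{\Delta}\,R\\
+\left(6r^2-8sr+2\Delta_{rr}-\lambda\right)R=0
\end{multline}
and $\mathcal S_sS=\lambda S$, where
\[
\mathcal S_sS=-(DS_y)_y+\left[\frac{4\Xi^2y^2}D+2b-2a^2y^2+\frac{4ia\Xi sy-a^2s^2(1-y^2)}{1-a^2y^2}\right]S .
\]
The indicial exponents of $\mathcal S_s$ at each endpoint of $(-1,1)$ are $1$ and $-1$. Its eigenfunctions in
$L^2(-1,1)$ are therefore $1-y^2$ times analytic functions, so they are smooth as functions of spin weight $2$.
The operator $\mathcal S_0$ is self-adjoint with compact resolvent and simple eigenvalues. We list them as
$\lambda_2<\lambda_3<\cdots$. For $a=0$ we have $\lambda_\ell=L-2$.

From now on, with $z=1/r$, we let
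\[
h=z^4\Delta=1+bz^2-2Mz^3+a^2z^4,\qquad \varrho=1+a^2z^2,\qquad x=-\int_0^z\frac\varrho h\,dz,
\]
and $v=t+x$. The role of $\alpha$ is played by $\Delta^2r^{-3}\Psi_0$. We say that $\Psi_0$ is \emph{regular}
if this quantity is smooth in $(v,z)$ up to the horizon and up to infinity. The optimally dissipative condition,
taken with respect to the principal null directions, requires that it vanish at $z=0$.

\begin{thm}\label{thmKerr}
Let $|a|<1$ and $\ell\geq2$. For all sufficiently large $r_+$, the Teukolsky equation on Kerr--AdS has a nonzero
regular axisymmetric solution $\Psi_0=e^{st}R(r)S(y)$ with $s>0$ which satisfies the optimally dissipative
condition. As $r_+\to\infty$,
\[
12Ms\longrightarrow\Gamma:=\lambda_\ell(\lambda_\ell+2b)-12a^2>0 .
\]
\end{thm}

\begin{rem}
These black holes satisfy the Hawking--Reall bound $r_+^2>|a|$. For large $r_+$ they are mode stable under the
reflecting condition \cite{GH1}. Unlike Theorem \ref{main1}, Theorem \ref{thmKerr} is a statement about the
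Teukolsky equation only.
\end{rem}

The proof uses one lemma for each of the two separated equations.

\begin{lem}\label{lmAng}
We have $\Gamma>0$. For real $s$ near $0$, the operator $\mathcal S_s$ has a real eigenvalue $\lambda(s)$ which
depends continuously on $s$, with $\lambda(0)=\lambda_\ell$.
\end{lem}

\begin{proof}
The operator $\mathcal S_s-\mathcal S_0$ is bounded, and is polynomial in $s$. So for small $s$ there is exactly
one eigenvalue $\lambda(s)$ near $\lambda_\ell$, and it is continuous in $s$ \cite[Chapter VII]{Ka}. For real $s$
the operator $\mathcal S_s$ commutes with the antilinear map $S(y)\mapsto\overline{S(-y)}$. Hence
$\overline{\lambda(s)}$ is an eigenvalue too, and $\lambda(s)$ is real.

Let $\lambda_*=-b+\sqrt{b^2+12a^2}$ be the larger root of $\lambda(\lambda+2b)=12a^2$. It remains to show that
$\lambda_2>\lambda_*$. From $D_y^2=4y^2(\Xi^2+4a^2D)$ we see that, for $u=DS$, the equation
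$\mathcal S_0S=\lambda S$ reads
\[
-Du_{yy}+D_yu_y-6a^2y^2u=\lambda u .
\]
For $\lambda=\lambda_*$ it is solved by $u_*=\beta-a^2y^2$, where $\beta=(\lambda_*+2b)/6$. As $b>2|a|$, we have
$\beta>|a|$, so $u_*>0$ on $[-1,1]$. For $\lambda=\lambda_2$ it is solved by $u=D^2u_1$, with $u_1$ smooth and
positive on $[-1,1]$. Therefore
\[
(\lambda_*-\lambda_2)\int_{-1}^1\frac{uu_*}{D^2}\,dy
=\left[\frac{u_yu_*-u(u_*)_y}D\right]_{-1}^1=\Big[2D_yu_1u_*\Big]_{-1}^1<0 .\qedhere
\]
\end{proof}

The substitution $R=\Delta^{-2}e^{sx}u$ turns \eqref{eqRad} into
\[
\Delta u_{rr}+\left(2s(r^2+a^2)-\Delta_r\right)u_r+(6r^2-6sr-\lambda)u=0 .
\]
With $U=z^3u$ we have $\Delta^2r^{-3}\Psi_0=e^{sv}U(z)S(y)$, and
\begin{equation}\label{eqU}
hU''-(h'+2s\varrho)U'+\left(6a^2z^2+6(sa^2-M)z-\lambda\right)U=0 .
\end{equation}

\begin{lem}\label{lmRad}
Set $\eps=z_+$. If $\eps$ is small, there is $\tau>0$ such that, for $s=\tau\eps^3$ and $\lambda=\lambda(s)$, the
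solution of \eqref{eqU} with $U(0)=0$ and $U'(0)=1$ is smooth on $[0,z_+]$. Moreover $\tau\to\Gamma/6$ as
$\eps\to0$.
\end{lem}

\begin{proof}
We let $\tau$ range over $[\Gamma/12,\Gamma/3]$. All constants and limits below are uniform in $\tau$, and
$O(\cdot)$ has its usual meaning as $\eps\to0$. Differentiating \eqref{eqU} twice, we find that $\phi=U''$
satisfies
\begin{equation}\label{eqPhi}
(h\phi')'-2s\varrho\phi'+\Pi\phi+8sa^2U'+12a^2U=0,
\end{equation}
where $\Pi=-6a^2z^2+(6M-2sa^2)z-\lambda-2b$. Equation \eqref{eqU} and its first derivative at $z=0$ give
$\phi(0)=2s$ and $\phi'(0)=4s^2+\lambda+2b$. As in Lemma \ref{lmPos} we set $E=e^{2sx}$ and
$V=Eh(z\phi'-\phi)$. Since $z\Pi+h'=-\lambda z-2sa^2z^2-2a^2z^3$, we obtain
\begin{equation}\label{eqV}
V'=E\left[\left(\lambda z+2sa^2z^2+2a^2z^3+2s\varrho\right)\phi-8sa^2zU'-12a^2zU\right].
\end{equation}

Next we rescale by writing $z=\eps\zeta$, $U=\eps\widetilde U(\zeta)$ and $\phi=\eps\Phi(\zeta)$, and we set
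$\Theta=Eh\phi'$. From $h(\eps)=0$ we get $2M\eps^3=1+O(\eps^2)$ and
\[
h=(1-\zeta)\left(1+\zeta+\zeta^2+O(\eps^2)\right),\qquad (1-\zeta)^{C\eps^4}\leq E\leq1 .
\]
Equation \eqref{eqPhi} becomes the system
\begin{gather*}
\widetilde U_{\zeta\zeta}=\eps^2\Phi,\qquad \Phi_\zeta=\frac\Theta{Eh},\\
\Theta_\zeta=-E\left[\left(3\zeta+O(\eps^2)\right)\Phi+O(\eps^2)\widetilde U_\zeta+O(\eps^2)\widetilde U\right].
\end{gather*}
The values of $(\widetilde U,\widetilde U_\zeta,\Phi,\Theta)$ at $\zeta=0$ tend to $(0,1,0,\lambda_\ell+2b)$.

Let $H(\zeta)=1+\sup_{[0,\zeta]}|\Theta|$. For small $\eps$ we have $Eh\geq\frac12(1-\zeta)^{3/2}$. Hence
$|\Phi|\leq CH(1-\zeta)^{-1/2}$ and $|\widetilde U|+|\widetilde U_\zeta|\leq CH$, so that
\[
H(\zeta)\leq C+C\int_0^\zeta H(\xi)(1-\xi)^{-1/2}\,d\xi .
\]
By Gronwall's lemma $H\leq C$. Consequently
\begin{equation}\label{eqDom}
|\Phi|\leq C(1-\zeta)^{-1/2},\qquad |\widetilde U|+|\widetilde U_\zeta|\leq C .
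\end{equation}
In particular $Eh\phi\to0$ at the horizon, and $\Theta$ has a real limit $\Theta_+(\tau,\eps)$ there. So $V$
tends to $\eps\Theta_+$ at the horizon, while $V(0)=-2\tau\eps^3$.

As $\eps\to0$ the equation for $\Phi$ tends to $((1-\zeta^3)\Phi_\zeta)_\zeta+3\zeta\Phi=0$, which is solved by
$\zeta$. Thus $\Phi\to(\lambda_\ell+2b)\zeta$ and $\widetilde U\to\zeta$, locally uniformly on $[0,1)$. We
integrate \eqref{eqV} and divide by $\eps^3$. By \eqref{eqDom} and dominated convergence, $\Theta_+$ is
continuous in $\tau$ and
\[
\eps^{-2}\Theta_+(\tau,\eps)\longrightarrow-2\tau+\int_0^1\left[\lambda_\ell(\lambda_\ell+2b)-12a^2\right]\zeta^2\,d\zeta
=-2\tau+\frac\Gamma3 .
\]
So for small $\eps$ the function $\Theta_+(\cdot,\eps)$ has a zero $\tau$, and $\tau\to\Gamma/6$.

It remains to see that $U$ is smooth when $\Theta_+=0$. Let $\kappa=-h'(z_+)/(2\varrho(z_+))$ and
$\nu=s/\kappa$. Then $0<\nu<1$ for small $\eps$. The indicial exponents of \eqref{eqU} at $z_+$ are $0$ and
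$2-\nu$. Hence
\[
U=U_1+C_0\,(z_+-z)^{2-\nu}U_2,
\]
where $U_1$ and $U_2$ are analytic near $z_+$ and $U_2(z_+)=1$. Now $Eh$ is asymptotic to a positive multiple
of $(z_+-z)^{1+\nu}$. So $\Theta_+=\lim EhU'''$ is a nonzero multiple of $C_0$, and $\Theta_+=0$ forces
$C_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmKerr}]
Take $s$ and $U$ from Lemma \ref{lmRad}, and let $S$ be an eigenfunction of $\mathcal S_s$ for the eigenvalue
$\lambda(s)$. Then $\Delta^2r^{-3}\Psi_0=e^{sv}US$ defines a regular solution, and it vanishes at $z=0$.
Finally $12Ms=6\tau\cdot2M\eps^3\to\Gamma$.
\end{proof}

\end{document}
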